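\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\G}{{\mathcal G}}

\begin{document}

\title{Rotating blow-up solutions for\\ a fractional semilinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct positive solutions to a fractional semilinear heat equation which blow up at the self-similar rate while turning infinitely many times around the blow-up point. They exist for every order $0<\theta<2$, every dimension $N\ge4$ and every power slightly above the Sobolev exponent. The same behavior arises from smooth compactly supported data, with any bounded nonnegative inhomogeneous term. Hence the theorem of Giga and Kohn, that type~I blow-up is asymptotically self-similar, fails for the fractional Laplacian of every order less than two.
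\end{abstract}

\noindent{\it MSC:} 35B44; 35K58; 35R11

\noindent{\it Keywords:} Semilinear heat equation; Fractional Laplacian; Blow-up; Self-similarity

\section{Introduction}

We study finite time blow-up for the Cauchy problem
\begin{equation}\label{P}
\left\{\begin{aligned}
&\partial_tu+(-\Delta)^{\frac\theta2}u=u^p+\mu,&&x\in\R^N,\ t>0,\\
&u(0)=u_0&&\mbox{in }\R^N,
\end{aligned}\right.
\end{equation}
where $0<\theta\le2$, $p>1$, and $u_0$, $\mu$ are nonnegative functions in $\R^N$. Hisa and Ishige \cite{HI} found how singular $u_0$ may be, and Hisa, Ishige and Takahashi \cite{HIT} did the same for $\mu$. For $N>\theta$ and $p>N/(N-\theta)$ the borderline singularities are $|x|^{-\theta/(p-1)}$ and $|x|^{-\theta p/(p-1)}$, which are invariant under the scaling of the equation. Our question is whether the singularities that the equation creates from bounded data are also scale invariant, at least asymptotically. We show that for $\theta<2$ they need not be.

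We first recall the classical case. Set $\beta:=1/(p-1)$ and, for $N>\theta$, $p_S:=(N+\theta)/(N-\theta)$. If $u$ blows up at time $T$, put
\begin{equation}\label{resc}
v(y,\tau):=(T-t)^\beta u\big((T-t)^{\frac1\theta}y,t\big),\qquad\tau:=-\log(T-t).
\end{equation}
When $\mu=0$, this function satisfies
\begin{equation}\label{V}
\partial_\tau v+(-\Delta)^{\frac\theta2}v+\frac1\theta y\cdot\nabla v+\beta v=v^p.
\end{equation}
The blow-up is of {\it type I} if $v$ is bounded. For $\theta=2$ and $\mu=0$, Giga and Kohn \cite{GK} proved the following.
\begin{itemize}
\item[(a)] For every $p>1$, equation \eqref{V} has a weighted energy which decreases strictly along bounded nonstationary solutions.
\item[(b)] For every $p>1$, type I blow-up is asymptotically self-similar: as $\tau_k\to\infty$, every locally uniform limit of $v(\cdot,\cdot+\tau_k)$ is independent of $\tau$.
\item[(c)] If $(N-2)p\le N+2$, these limits are constants.
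\end{itemize}
Property (c) can fail for larger $p$ (see \cite{BQ}). Properties (a) and (b) hold for all $p$, and much of the theory of blow-up rests on them (see \cite{QS}).

For $\theta<2$, the extension of this theory was begun by Deng, Sire, Wei and Wu \cite{DSWW}. They obtained a monotonicity formula and classified blow-up for $\theta=1$, $N\le4$ and $p$ in part of the subcritical range. For the different operator $(\partial_t-\Delta)^s$, results of Giga--Kohn type are given in \cite{Bu,SWWY}. To our knowledge it has not been known, for any $\theta<2$, whether (b) holds for all $p$. Since the equation is still a gradient flow with a comparison principle, one might expect that it does.

To state our results, let $G$ be the fundamental solution of $\partial_t+(-\Delta)^{\theta/2}$, and write $S(t)f:=G(\cdot,t)*f$.

\begin{definition}
Let $u_0,\mu\in L^\infty(\R^N)$ be nonnegative. A solution to problem \eqref{P} in $\R^N\times[0,T)$ is a nonnegative function $u$, bounded on $\R^N\times[0,T']$ for each $T'<T$, such that
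$$u(t)=S(t)u_0+\int_0^tS(t-s)\big(u(s)^p+\mu\big)\,ds,\qquad0<t<T.$$
\end{definition}

For $N\ge4$ we write $\R^N={\bf C}^2\times\R^{N-4}$ and set $J(z,x'):=(iz,0)$. Then $e^{sJ}$ is a $2\pi$-periodic group of rotations. Our first theorem gives exact rotating solutions.

\begin{theorem}\label{T1}
Let $N\ge4$ and $0<\theta<2$. Then there exists $\epsilon=\epsilon(N,\theta)>0$ with the following property. For any $p\in(p_S,p_S+\epsilon)$ there exist $\Omega\ne0$ and a smooth function $\Phi$ such that
$$0<\Phi(y)\le C(1+|y|)^{-\frac{\theta}{p-1}},\qquad Jy\cdot\nabla\Phi\not\equiv0,$$
and
\begin{equation}\label{rot}
u(x,t):=(T-t)^{-\frac1{p-1}}\,\Phi\left(\frac{e^{-\Omega\log(T-t)J}x}{(T-t)^{1/\theta}}\right)
\end{equation}
solves $\partial_tu+(-\Delta)^{\theta/2}u=u^p$ in $\R^N\times(-\infty,T)$ for any $T\in\R$.
\end{theorem}

The solution \eqref{rot} blows up only at the origin. It obeys $u(x,t)\le C|x|^{-\theta/(p-1)}$, which is the borderline singularity of \cite{HI}. The second theorem shows that the rotation is not caused by the slow decay of $\Phi$, and that it survives an inhomogeneous term.

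\begin{theorem}\label{T2}
Let $N$, $\theta$, $p$, $\Omega$ and $\Phi$ be as in Theorem~{\rm\ref{T1}}. Let $\mu\in L^\infty(\R^N)$ be nonnegative and $0<\gamma<\beta$. Then there exist $T>0$ and a nonnegative $u_0\in C_0^\infty(\R^N)$ such that problem \eqref{P} has a solution in $\R^N\times[0,T)$ whose rescaling \eqref{resc} satisfies
$$\sup_{y\in\R^N}\big|v(y,\tau)-\Phi(e^{\Omega\tau J}y)\big|\le Ce^{-\gamma\tau},\qquad\tau\ge-\log T.$$
\end{theorem}

Since $\Phi(e^{\Omega\tau J}y)$ is a nonstationary periodic solution of \eqref{V}, we obtain

\begin{corollary}
Let $N$, $\theta$ and $p$ be as in Theorem~{\rm\ref{T1}}. Then {\rm(a)} and {\rm(b)} are both false. The solution in Theorem~{\rm\ref{T2}} has type~I blow-up at the origin, and the limit points of $v(\cdot,\tau)$ form a circle. None of them is a stationary solution of \eqref{V}.
\end{corollary}

\begin{remark}
{\rm(i) The ansatz \eqref{rot} is the analogue of one proposed by Perelman for the Navier--Stokes equations, where the existence of such singularities is an open problem. See \cite{BT,PV}.

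(ii) We make no claim for $N\le3$, for $p\le p_S$, or about the stability of these solutions.}
\end{remark}

The profile $\Phi$ is a perturbation of a finite sum of bubbles, that is, of solutions of the critical stationary equation. It is found by a finite-dimensional reduction of the kind used for slightly supercritical elliptic problems in \cite{DFM}, with $\Omega$ as one of the unknowns. The difficulty is to prove that $\Omega\ne0$, because at leading order the reduced equations always give $\Omega=0$. We show that $\Omega=0$ would force a further quantity, the torque \eqref{tor}, to vanish. For $\theta=2$ this follows from the reduced equations, in agreement with (b). For $\theta<2$ it is an independent condition, and it fails for two slightly shifted lattices on concentric Clifford tori. Bubbles were placed on such tori, for another purpose, in \cite{DMPP}. Theorem~\ref{T2} is a stable manifold argument, in the spirit of \cite{CRS}.

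Section~2 contains estimates of potentials, and Section~3 the choice of the lattices. In Section~4 we construct the profile. In Section~5 we show that it rotates and complete the proof of Theorem~\ref{T1}. Section~6 proves Theorem~\ref{T2}.

\section{Preliminary lemmas on potentials}

From now on $N\ge4$ and $0<\theta<2$. We write
$$L:=(-\Delta)^{\frac\theta2},\qquad m:=N-\theta,\qquad q:=p_S,\qquad\alpha:=\frac\theta{p-1}.$$
Note that $m>2>\theta$ and $N>2\theta$. We write $f\asymp g$ if $C^{-1}g\le f\le Cg$, and $\langle y\rangle:=1+|y|$. The space of continuous functions vanishing at infinity is denoted by $C_\infty$. We have
\begin{equation}\label{G}
G(x,t)\asymp t\,(t^{\frac1\theta}+|x|)^{-N-\theta},\qquad|\nabla^kG(x,t)|\le C_k\,t\,(t^{\frac1\theta}+|x|)^{-N-\theta-k}.
\end{equation}
See \cite{BJ}. The second estimate follows from the first, since $\nabla G$ is $-2\pi x$ times the kernel in dimension $N+2$. Let $I[f]:=\int_0^\infty S(t)f\,dt$ be the Riesz potential.

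For a suitable $c_0>0$, the bubble $U(y):=c_0(1+|y|^2)^{-m/2}$ satisfies $U=I[U^q]$. We use the theorem of D\'avila, del Pino and Sire \cite{DDS}:
\begin{itemize}
\item[(N)] Every bounded solution of $L\phi=qU^{q-1}\phi$ in $\R^N$ is a linear combination of $\frac m2U+y\cdot\nabla U$ and $\partial_1U,\dots,\partial_NU$.
\end{itemize}
With $c_1:=c_0\int U^q\,dy$, we define a large parameter $\ell$, and then $\delta$ and $R$, by
\begin{equation}\label{par}
p-q=\frac{(q+1)c_1}{\int U^{q+1}dy}\,\ell^{-m},\qquad\delta:=\frac{Nmc_1}{\int|\nabla U|^2dy}\,\ell^{-m-2},\qquad R:=\delta^{-\frac1\theta}.
\end{equation}
Thus $p\downarrow q$ corresponds to $\ell\to\infty$. For large $\ell$ we have $R\ge\ell^2$ and $\alpha>1$.

A {\it configuration} consists of finitely many distinct points $\xi_j\in\R^N$, numbers $\lambda_j>0$, and a number $\omega\in[-1,1]$. Configurations range over a fixed compact family, on which $|\xi_j-\xi_k|\ge10\kappa>0$ for $j\neq k$. Constants do not depend on $\ell$ or on the configuration, and $o(1)$ refers to $\ell\to\infty$. Set $x_j:=\ell\xi_j$ and
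$$d_j(y):=1+|y-x_j|,\qquad d:=\min\{R,\min_jd_j\},\qquad\varpi(y):=(\ell+\min\{|y|,R\})^{-m}.$$
Then $\varpi\asymp(\ell+d)^{-m}$. We shall solve
\begin{equation}\label{W}
Lw+\delta\Lambda w=w^p,\qquad\Lambda:=\alpha+(y+\omega Jy)\cdot\nabla.
\end{equation}
The semigroup generated by $-L-\delta\Lambda$ is $f\mapsto e^{-\alpha\delta s}[S(t_s)f](y^s)$, where
$$t_s:=\frac{1-e^{-\theta\delta s}}{\theta\delta},\qquad y^s:=e^{-\delta s}e^{-\delta\omega sJ}y.$$
Hence the inverse of $L+\delta\Lambda$ is $\G:=\G_\alpha$, where
$$\G_a[f](y):=\int_0^\infty e^{-a\delta s}[S(t_s)f](y^s)\,ds,\qquad a\ge1.$$
This operator preserves $C_\infty$ and maps bounded sets of $L^\infty$ to equicontinuous sets. We often use
\begin{equation}\label{drift}
t_s\asymp s,\qquad|x_j^s-x_j|\le C\delta\ell s\le C(1+s^{\frac1\theta})\qquad\mbox{for }0\le\delta s\le2.
\end{equation}
The last inequality is clear if $\theta\le1$. If $\theta>1$, it follows from $\delta\ell s^{1-1/\theta}\le C\ell/R$.

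\begin{lemma}\label{L1}
{\rm(i)} If $\theta<b<N$, then $\G_a[d^{-b}]\le Cd^{\theta-b}$.

{\rm(ii)} If $|f|\le d^{-N}$ and $\int_{B(0,R)}|f|\,dy\le1$, then $|\G_a[f]|\le Cd^{-m}$.

{\rm(iii)} If $\theta<b\le2\theta$, then $\G_a[d^{-b}\varpi]\le C\min\{d,\ell\}^{\theta-b}\varpi$.

{\rm(iv)} Let $|f_\ell|\le Cd^{-2\theta}$, with $\ell\to\infty$ and $a$ bounded. Then a subsequence of $\G_a[f_\ell](x_j+\cdot)$ converges locally uniformly. If $f_\ell(x_j+\cdot)\to f$ locally uniformly, the limit is $I[f]$.
\end{lemma}
{\bf Proof.}
In case (i) put $f=d^{-b}$, and in case (ii) put $b=N$. Split the convolution at $|y'-y|=d(y)/2$. Then \eqref{G} gives
$$S(t)|f|\le C(d+t^{\frac1\theta})^{-b},\qquad0<t\le R^\theta/\theta.$$
If $\delta s\le1$, then $d(y)\le C(d(y^s)+s^{1/\theta})$ by \eqref{drift}. If $\delta s\ge1$, then $t_s\asymp R^\theta$. Therefore
\begin{equation}\label{St}
[S(t_s)|f|](y^s)\le C\min\{d(y)+s^{\frac1\theta},R\}^{-b}.
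\end{equation}
Integration against $e^{-a\delta s}ds$ proves (i) and (ii).

Where $d\le\ell$, assertion (iii) follows from (i) and $\varpi\le\ell^{-m}$. Where $d\ge\ell$, it follows from (ii) applied to a small multiple of $\ell^{b-\theta}d^{-b}\varpi$.

For (iv), the ranges $s<\eta$ and $s>1/\eta$ contribute uniformly little when $\eta$ is small and $\ell$ is large, by \eqref{St}. In the remaining range $S(t_s)f_\ell$ has bounded gradient, $t_s\to s$, and $y^s-y\to0$ for $y-x_j$ bounded. $\Box$

\begin{lemma}\label{L2}
Let $w=\G[w^p]$, $0<w\le Cd^{-m}$, and $w\ge C^{-1}$ in each $B(x_j,1)$. Then $w$ is smooth, and in $B(0,2R)$ we have
$$w\asymp d^{-m},\qquad|\nabla^kw|\le C_kd^{-m-k},\qquad|\nabla^k(w^p)|\le C_kd^{-N-\theta-k}.$$
\end{lemma}
{\bf Proof.}
Let $y\in B(0,4R)$ and $r=d(y)$, and let $x_j$ be the nearest center. In $\G[w^p](y)$ keep only $r^\theta\le s\le2r^\theta$ and the part of $w^p$ in $B(x_j,1)$. By \eqref{G} and \eqref{drift} we get $w(y)\ge cr^{-m}$.

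Now fix $\bar y\in B(0,2R)$ and $r=d(\bar y)$. The function
$$u(y,t):=e^{-\alpha\delta s}w(y^s),\qquad e^{\theta\delta s}=1-\theta\delta t,$$
solves $\partial_tu+Lu=u^p$ for $t\le0$ in the integral sense, and $u(0)=w$. Put $\tilde u(x,t):=r^mu(\bar y+rx,r^\theta t)$. Then
$$\partial_t\tilde u+L\tilde u=\vartheta\tilde u^p,\qquad\vartheta:=r^{\theta-m(p-1)}\le1.$$
By \eqref{drift} there is $c>0$ such that, for $-c\le t\le0$, we have $\tilde u\asymp1$ in $B(0,1/4)$. For these $t$, the integrals of $\tilde u$ and $\vartheta\tilde u^p$ over $B(0,\rho)$ are at most $C\rho^N$ for $\rho\ge1$.

Write Duhamel's formula from $t=-c$ and split the source by a cut-off function. By \eqref{G}, the initial term and the outer part of the source give functions whose $x$-derivatives of all orders are bounded in a smaller cylinder. The inner part gains $\theta/2$ derivatives, because $\|S(t)g\|_{C^{k+\theta/2}}\le Ct^{-1/2}\|g\|_{C^k}$ in the H\"older--Zygmund scale. Repeating this on shrinking cylinders bounds all $x$-derivatives of $\tilde u$ at $(0,0)$. Since $mp\ge N+\theta$, the estimates follow. The same argument, without uniform constants, gives smoothness everywhere. $\Box$

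\begin{lemma}\label{L3}
Let $r>0$ and $b>0$ with $b\ne N$. If $|\nabla^if(y)|\le(r+|y-x_0|)^{-b-i}$ for $i=0,1,2$, then
$$|\nabla^2S(t)f(x)|\le Cr^{\min\{0,N-b\}}\big(r+t^{\frac1\theta}+|x-x_0|\big)^{-\min\{b,N\}-2}.$$
\end{lemma}
{\bf Proof.}
Let $\rho:=r+t^{1/\theta}+|x-x_0|$. If $\rho\le2r$, use $\|\nabla^2f\|_\infty\le r^{-b-2}$. Otherwise, cut $f$ smoothly between the distances $\rho/8$ and $\rho/4$ from $x_0$. The outer part has second derivatives at most $C\rho^{-b-2}$. On the support of the inner part, $|\nabla^2G(x-\cdot,t)|\le C\rho^{-N-2}$. The $L^1$ norm of that part is at most $C\rho^{N-b}$ if $b<N$, and $Cr^{N-b}$ if $b>N$. $\Box$

\section{Preliminary lemmas on configurations}

Set $\nu:=m/2>1$ and $\nu':=\nu+1-\theta/2$, so that $\nu'>\nu$. For a configuration, put $P_{jk}:=(\lambda_j\lambda_k)^\nu|\xi_j-\xi_k|^{-m}$ and
\begin{equation}\label{bal}
E_j^0:=1-\sum_{k\ne j}P_{jk},\qquad E_j:=\lambda_j^{\theta-2}(\xi_j+\omega J\xi_j)-\sum_{k\ne j}P_{jk}\frac{\xi_j-\xi_k}{|\xi_j-\xi_k|^2}.
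\end{equation}
The reduced equations will be $E_j^0=0$ and $E_j=0$. We define the {\it torque} by
\begin{equation}\label{tor}
{\mathcal T}:=\sum_{j\ne k}(\lambda_j\lambda_k)^\nu\,\frac{(J\xi_k\cdot\xi_j)(|\xi_j|^2-|\xi_k|^2)}{|\xi_j-\xi_k|^{2\nu'+2}}.
\end{equation}

Let $K$ and $M$ be odd integers. Let $\Gamma\subset O(N)$ be the finite group generated by three maps:
\begin{itemize}
\item $(z,x')\mapsto(e^{2\pi i/K}z,x')$;
\item the real $2\times2$ rotation matrix of angle $2\pi/M$, acting on $z$;
\item $(z_1,z_2,x')\mapsto(z_1,-z_2,-x')$.
\end{itemize}
It commutes with $J$. We take for $\{\xi_j\}$ the $\Gamma$-orbits of $\xi_1:=r_1e^{i\psi}(1,0)$ and $\xi_2:=r_2(1,0)$, where $r_1>r_2>0$. These are the $2KM$ points
$$r_1e^{i(\psi+s_1)}(\cos s_2,\sin s_2),\quad r_2e^{is_1}(\cos s_2,\sin s_2),\qquad s_1\in\tfrac{2\pi}K\Z,\quad s_2\in\tfrac{2\pi}M\Z,$$
with $s_1$ and $s_2$ taken modulo $2\pi$. We let $\lambda_j=\lambda_1$ on the first orbit and $\lambda_j=\lambda_2$ on the second. This leaves six parameters $(\lambda_1,\lambda_2,r_1,r_2,\psi,\omega)$.

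By equivariance, $E_j$ lies in the span of $\xi_j$ and $J\xi_j$. Hence \eqref{bal} is determined by
\begin{equation}\label{six}
E:=\big(E_j^0,\ \xi_j\cdot E_j,\ J\xi_j\cdot E_j\big)_{j=1,2}\in\R^6.
\end{equation}

\begin{proposition}\label{P3}
There exist $K$, $M$ and a compact family ${\mathcal P}$ of such configurations with the following properties.

{\rm(i)} Every continuous map ${\mathcal P}\to\R^6$ which is uniformly close enough to $E$ has a zero.

{\rm(ii)} At every zero of $E$ in ${\mathcal P}$ we have ${\mathcal T}\ne0$.
\end{proposition}

For the proof, set $X:=\log(r_1/r_2)$ and
$$\Sigma_b(X,\psi):=\sum_{s_1,s_2}\big(\cosh X-\cos(\psi+s_1)\cos s_2\big)^{-b},$$
$$\Sigma^*:=\sum_{(s_1,s_2)\ne(0,0)}(1-\cos s_1\cos s_2)^{-\nu},\qquad A:=\frac{\sinh X\;\Sigma_{\nu+1}}{\Sigma^*+\Sigma_\nu}.$$

\begin{lemma}\label{L4}
There exist odd $K$, $M$ and a rectangle $D=[X_-,X_+]\times[\psi_-,\psi_+]$ with $X_->0$ such that

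{\rm(i)} $\pm(\tanh(\theta X/2)-A)>0$ on the sides $X=X_\pm$;

{\rm(ii)} $\pm\partial_\psi\Sigma_\nu>0$ on the sides $\psi=\psi_\pm$;

{\rm(iii)} $\partial_\psi\Sigma_\nu$ and $\partial_\psi\Sigma_{\nu'}$ have no common zero in $D$.
\end{lemma}
{\bf Proof.}
In this proof $K\to\infty$ and $\rho:=M/K\to\infty$. We write $X=h/K$ and $\psi=\varphi/K$, where $1/2\le h\le1$ and $1\le\varphi\le\pi-1$.

\underline{Step 1.} The summands do not change when $\pi$ is added to both $s_1$ and $s_2$. Since $K$ and $M$ are odd, we may therefore sum over $s_1=\pi k/K$ and $s_2=\pi j/M$ with $k\equiv j\pmod 2$, $\psi+s_1\in[-\pi/2,\pi/2)$ and $s_2\in[-\pi,\pi)$. In this range the base of the power is comparable to $X^2+(\psi+s_1)^2+s_2^2$. Near the origin it is asymptotic to one half of this quantity.

For fixed $k$, the sum over $j$ is a Riemann sum in the variable $Ks_2$, with mesh $2\pi/\rho$. By dominated convergence, for $b>1$,
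\begin{equation}\label{lim}
\frac{\Sigma_b}{MK^{2b-1}}\to H_b(h,\varphi):=\gamma_b\sum_{k\in\Z}\big(h^2+(\varphi+\pi k)^2\big)^{\frac12-b}\quad\mbox{in }C^2,
\end{equation}
with some $\gamma_b>0$. In $\Sigma^*$ the row $k=0$ dominates, since the other rows contribute $O(MK^{2\nu-1})$. Thus $\Sigma^*/M^{2\nu}\to\gamma^*>0$.

The function $H_b$ is strictly decreasing in $h$ and even about $\varphi=\pi/2$. Also $\partial_\varphi^2H_b>0$, term by term, because $|\varphi+\pi k|\ge1\ge h$. We have
$$\frac A{\tanh(\theta X/2)}=(1+o(1))\,\frac{2}{\theta\gamma^*}\,\frac{K^{m+1}}{M^{m-1}}\,H_{\nu+1}(h,\varphi).$$
Choose $M=M(K)$ so that this tends to $H_{\nu+1}(h,\varphi)/H_{\nu+1}(3/4,\pi/2)$. Then $\rho\asymp K^{2/(m-1)}$. Let $D$ be given by $1/2\le h\le1$ and $|\varphi-\pi/2|\le\eta$, with a small fixed $\eta>0$. Then (i) and (ii) hold for large $K$.

\underline{Step 2.} The binomial series gives
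$$\Sigma_b=\sum_{n=0}^\infty\frac{(b)_n}{n!}(\cosh X)^{-b-n}C_n(\psi)D_n,$$
where $(b)_n=b(b+1)\cdots(b+n-1)$ and
$$C_n(\psi):=\sum_{s_1}\cos^n(\psi+s_1),\qquad D_n:=\sum_{s_2}\cos^ns_2.$$
Let $\Sigma_b^e$ and $\Sigma_b^o$ be the sums over even and odd $n$. Since $C_n(\pi/K-\psi)=(-1)^nC_n(\psi)$, the function $\Sigma_b^e$ is the even part of $\Sigma_b$ about $\varphi=\pi/2$. So it also satisfies \eqref{lim}, and $|\partial_\psi\Sigma_b^e|\asymp MK^{2b}|\varphi-\pi/2|$. In particular,
\begin{equation}\label{even}
|\partial_\psi\Sigma_{\nu'}^e|\le CK^{2(\nu'-\nu)}|\partial_\psi\Sigma_\nu^e|.
\end{equation}

\underline{Step 3.} Let $n\ge3$ be odd. Put $g_n(t):=\cos^{n-1}t\,\sin t$ for $0\le t\le\pi/2$, and $g_n(t):=0$ for $t>\pi/2$. With $\psi':=\pi/K-\psi$, the change of representatives in Step~1 gives
$$-C_n'(\psi)=n\sum_{k\ge0}(-1)^k\Big[g_n\Big(\psi+\frac{\pi k}K\Big)+g_n\Big(\psi'+\frac{\pi k}K\Big)\Big].$$
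If $n>K^2$, then $g_n$ is nonincreasing on $[1/K,\infty)$. Since $\psi,\psi'\ge1/K$, it follows that
$$-C_n'(\psi)\ge n\big[g_n(\psi)-g_n(\psi+\pi/K)\big]\ge0.$$
Next, $D_n/M$ is the probability that a simple random walk lies in $M\Z$ after $n$ steps. For odd $n$ the walk is not at zero, so Hoeffding's inequality gives $0\le D_n\le2Me^{-M^2/2n}$.

Consider the series for $-\partial_\psi\Sigma_b^o$, with $b\in\{\nu,\nu'\}$, and set $n_0:=K^2\rho^{1/2}$.
\begin{itemize}
\item The terms with $n\le n_0$ have total absolute value at most $K^Ce^{-\rho^{3/2}/2}$.
\item The terms with $n>n_0$ are nonnegative.
\item The term with $n=KM=K^2\rho$ is at least $e^{-C\rho}$. Indeed, for this $n$ we have $(b)_n\ge n!$, $(\cosh X)^{-n}\ge e^{-\rho/2}$ and $-C_n'\ge e^{-C\rho}$. Stirling's formula for the probability of the position $M$ gives $D_n\ge e^{-C\rho}$.
\end{itemize}
Since $\rho$ is comparable to a positive power of $K$, the terms with $n\le n_0$ are negligible. Using $(\nu')_n/(\nu)_n\ge cn^{\nu'-\nu}$, we obtain
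\begin{equation}\label{odd}
|\partial_\psi\Sigma_{\nu'}^o|\ge c\,(K^2\rho^{\frac12})^{\nu'-\nu}\,|\partial_\psi\Sigma_\nu^o|>0.
\end{equation}
At a common zero of $\partial_\psi\Sigma_\nu$ and $\partial_\psi\Sigma_{\nu'}$ we would have $|\partial_\psi\Sigma_b^e|=|\partial_\psi\Sigma_b^o|$ for $b=\nu,\nu'$. Then \eqref{even} and \eqref{odd} give $\rho^{(\nu'-\nu)/2}\le C$. This is false for large $K$, which proves (iii). $\Box$

\medskip\noindent
{\bf Proof of Proposition~\ref{P3}.}
Fix $K$, $M$ and $D$ as in Lemma~\ref{L4}. Use the coordinates $(X,\psi,Q_1,Q_2,r,\omega)$, where $r:=\sqrt{r_1r_2}$ and $Q_j:=(\lambda_j/\sqrt2r_j)^\nu$. Put $b_j:=\lambda_j^{\theta-2}r_j^2$. We have
$$|\xi_j-\xi_k|^2=2r_1r_2\big(\cosh X-\cos(\psi+s_1)\cos s_2\big)$$
for points in different orbits, and $2\xi_j\cdot(\xi_j-\xi_k)=|\xi_j-\xi_k|^2+|\xi_j|^2-|\xi_k|^2$. The terms of $J\xi_j\cdot E_j$ coming from the orbit of $\xi_j$ cancel under $s_1\mapsto-s_1$. Hence a fixed invertible linear map takes $E$ to
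\begin{align*}
F_1&=Q_1^2\Sigma^*+Q_1Q_2\Sigma_\nu-1,&F_2&=Q_2^2\Sigma^*+Q_1Q_2\Sigma_\nu-1,\\
F_3&=b_1+b_2-1,&F_4&=\omega(b_1+b_2),\\
F_5&=b_1-b_2-Q_1Q_2\sinh X\;\Sigma_{\nu+1},&F_6&=\omega(b_1-b_2)+\nu^{-1}Q_1Q_2\,\partial_\psi\Sigma_\nu.
\end{align*}
For each $(X,\psi)\in D$, the system $F_1=\dots=F_4=0$ has a unique solution. It is given by $Q_1=Q_2=(\Sigma^*+\Sigma_\nu)^{-1/2}$, $\omega=0$ and one value of $r$. Its Jacobian in $(Q_1,Q_2,r,\omega)$ is block triangular and invertible. So $(X,\psi,F_1,\dots,F_4)$ are coordinates near this surface of solutions.

On the surface $b_1/b_2=e^{\theta X}$. Thus $F_5=\tanh(\theta X/2)-A$ there, and $F_6$ is a positive multiple of $\partial_\psi\Sigma_\nu$. Let ${\mathcal P}$ be the box $(X,\psi)\in D$, $|F_1|,\dots,|F_4|\le\eta'$, with $\eta'>0$ small. By Lemma~\ref{L4}, each $F_i$ has strictly opposite signs on the corresponding pair of opposite faces. The Poincar\'e--Miranda theorem gives (i).

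In \eqref{tor} only pairs from different orbits contribute. Summing them shows that ${\mathcal T}$ is a nonzero multiple of $(r_1^2-r_2^2)\partial_\psi\Sigma_{\nu'}$. At a zero of $E$ we have $\partial_\psi\Sigma_\nu=0$, so (ii) follows from Lemma~\ref{L4}\,(iii). $\Box$

\section{Proof of Theorem~\ref{T1}: construction of the profile}

From now on configurations range over ${\mathcal P}$. Set
$$U_j(y):=\lambda_j^{-\nu}U\Big(\frac{y-x_j}{\lambda_j}\Big),\qquad W:=\sum_jU_j,$$
$$Z_{j0}:=\lambda_j\partial_{\lambda_j}U_j,\qquad Z_{ji}:=\partial_iU_j\quad(1\le i\le N),\qquad Y_{ji}:=qU_j^{q-1}Z_{ji}=LZ_{ji}.$$
Let $\chi$ be a fixed smooth radial cut-off function, rescaled so that $\chi=1$ in $B(0,R)$ and $\chi=0$ outside $B(0,2R)$.

\begin{proposition}\label{P4}
For every large $\ell$ there exist a configuration in ${\mathcal P}$ and a positive function $w\in C_\infty$ such that
$$w=\G[w^p],\qquad|w-W|\le C\varpi,\qquad E=o(1).$$
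\end{proposition}
{\bf Proof.}
We give $C_\infty$ the norm $\|\phi\|:=\sup|\phi|/\varpi$. For fixed $\ell$ it is equivalent to the supremum norm. Put $V_W:=q\sum_jU_j^{q-1}$, so that $V_W\le Cd^{-2\theta}$.

\underline{Step 1.} We claim that, for each $g\in C_\infty$, the problem
\begin{equation}\label{lin}
\phi-\G\Big[V_W\phi+\ell^{-m}\sum_{j,i}c_{ji}Y_{ji}\Big]=g,\qquad\int Y_{ji}\phi\,dy=0\ \mbox{ for all }j,i,
\end{equation}
has a unique solution $(\phi,c)$, and that $\|\phi\|+|c|\le C\|g\|$. The map $\phi\mapsto\G[V_W\phi]$ is compact on $C_\infty$. By the Fredholm alternative it suffices to prove the estimate.

Suppose that $\|\phi\|+|c|=1$ and $\|g\|\to0$ along a sequence $\ell\to\infty$. The expression in brackets in \eqref{lin} is at most $Cd^{-2\theta}\varpi$. Lemma~\ref{L1}\,(iii) gives
\begin{equation}\label{dec}
|\phi|\le\big(C\min\{d,\ell\}^{-\theta}+o(1)\big)\varpi.
\end{equation}
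By Lemma~\ref{L1}\,(iv), along a subsequence $\ell^m\phi(x_j+\cdot)$ converges locally uniformly to a bounded function $\phi_j$. With the limiting bubble centered at the origin, we have
$$\phi_j=I[qU_j^{q-1}\phi_j]+\sum_ic_{ji}Z_{ji},\qquad\int Y_{ji}\phi_j\,dy=0.$$
Multiply by $Y_{jk}$ and integrate. Since $I[Y_{jk}]=Z_{jk}$, we get $\sum_ic_{ji}\int Y_{jk}Z_{ji}\,dy=0$. This matrix is positive definite, so the limit of $c$ is zero. Then (N) and the orthogonality give $\phi_j=0$. Together with \eqref{dec} this implies $\|\phi\|+|c|\to0$, a contradiction.

\underline{Step 2.} We find $\phi$, orthogonal to all $Y_{ji}$, such that $w:=W+\phi$ satisfies
\begin{equation}\label{proj}
w=\G\Big[w_+^p+\ell^{-m}\sum_{j,i}c_{ji}Y_{ji}\Big].
\end{equation}
Since $W=\G[\sum U_j^q+\delta\Lambda W]$, this is \eqref{lin} with
$$g=\G\Big[W^p-\sum_jU_j^q\Big]-\G[\delta\Lambda W]+\G\big[(W+\phi)_+^p-W^p-V_W\phi\big].$$

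In $B(x_j,\kappa\ell)$ we have $W-U_j\le C\ell^{-m}$ and $|U_j^p-U_j^q|\le C\ell^{-m}d^{-2\theta}$. Outside these balls $W^p+\sum U_j^q\le Cd^{-N-\theta}$. Hence
\begin{equation}\label{err}
\Big|W^p-\sum_jU_j^q\Big|\le Cd^{-2\theta}\varpi,
\end{equation}
and the first term of $g$ has bounded norm.

Next, $\delta|\Lambda W|\le C\delta(\ell+d)d^{-m-1}$. A fixed multiple of this function satisfies the hypotheses of Lemma~\ref{L1}\,(ii), so $|\G[\delta\Lambda W]|\le Cd^{-m}$. The function is also at most $C\delta\ell d^{-m}$, so Lemma~\ref{L1}\,(i) gives $|\G[\delta\Lambda W]|\le C\delta\ell\le\ell^{-m}$. Thus the second term has bounded norm.

Finally, let $\|\phi\|$ be bounded. Then $|p(W+\phi)_+^{p-1}-V_W|$ is at most $Cd^{-2\theta}$, and it tends to zero uniformly where $d$ is bounded. It is therefore $o(1)d^{-3\theta/2}$. By Lemma~\ref{L1}\,(iii), the third term has Lipschitz constant $o(1)$ on every fixed ball.

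The contraction mapping theorem now gives a solution of \eqref{proj} with $\|\phi\|\le C$, unique in a fixed large ball. For fixed $\ell$ all the operators involved are strongly continuous in the parameters, so $(\phi,c)$ depends continuously on them. By uniqueness, $w$ is $\Gamma$-invariant.

\underline{Step 3.} Define, in the sense of distributions,
$${\mathcal E}_{ji}:=\int(Lw+\delta\Lambda w-w_+^p)\,\chi Z_{ji}\,dy.$$
The matrix $\int Y_{j'i'}\chi Z_{ji}\,dy$ is invertible for large $\ell$, since its entries with $j\ne j'$ are $o(1)$. By \eqref{proj}, $c=0$ if all ${\mathcal E}_{ji}$ vanish. We prove that
\begin{equation}\label{red}
\ell^m{\mathcal E}_{j0}=\nu c_1E_j^0+o(1),\qquad\ell^{m+1}({\mathcal E}_{j1},\dots,{\mathcal E}_{jN})=mc_1E_j+o(1).
\end{equation}
Write $Z=Z_{ji}$ and $Y=Y_{ji}$. Let $\iota=0$ if $i=0$, and $\iota=1$ otherwise. Then $|Z|\le Cd_j^{-m-\iota}$. We call a term {\it negligible} if it is $o(\ell^{-m-\iota})$. We have
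$${\mathcal E}_{ji}=\int\phi\,(L+\delta\Lambda^*)(\chi Z)\,dy+\delta\int\chi Z\Lambda W\,dy-\int\Big(w_+^p-\sum_kU_k^q\Big)\chi Z\,dy.$$

{\it The first integral.} We use $\int Y\phi\,dy=0$ and
$$|L(\chi Z)-Y|\le CR^{-N}(1+|y|/R)^{-N-\theta},\qquad|\Lambda^*(\chi Z)|\le C\ell d_j^{-m}.$$
The integral is $O(R^{-m}+\delta\ell^{1+\theta-m})$, which is negligible.

{\it The second integral.} We have $\Lambda U_k=\ell(\xi_k+\omega J\xi_k)\cdot\nabla U_k+O(d_k^{-m})$. Since $2m>N$, the integral of $d_j^{-m}d_k^{-m}$ is bounded, and it is $o(1)$ if $k\ne j$. So this term is negligible for $i=0$. For $i\ge1$, by \eqref{par} it equals
$$mc_1\ell^{-m-1}\big(\lambda_j^{\theta-2}(\xi_j+\omega J\xi_j)_i+o(1)\big).$$

{\it The third integral.} Let $B_j:=B(x_j,\kappa'\ell)$, with $\kappa'>0$ so small that $|w-U_j|\le U_j/2$ in $B_j$. By \eqref{err}, the function $|w_+^p-\sum U_k^q|$ is at most $Cd^{-2\theta}\varpi$, whose integral over $B(0,2R)$ is $O(\ell^{-\theta})$. Hence the region outside $B_j$ is negligible. In $B_j$, with $W_j:=W-U_j$,
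$$w^p-U_j^q=(p-q)U_j^q\log U_j+qU_j^{q-1}(W_j+\phi)+O(\ell^{-2m}d_j^{m-2\theta}).$$
Three contributions are negligible.
\begin{itemize}
\item The remainder gives $O(\ell^{-m-\theta-\iota}+\ell^{-2m}\log\ell)$.
\item By orthogonality, $\int_{B_j}Y\phi\,dy=O(\ell^{-m-\theta-\iota})$.
\item For $k\ne j$ we have $\int_{B_j}U_k^qZ\,dy=O(\ell^{-N-\iota})$. For $i\ge1$ this uses that $Z$ is odd about $x_j$.
\end{itemize}
The logarithmic term vanishes for $i\ge1$, by oddness. For $i=0$, differentiation in $\lambda_j$ gives
$$\int U_j^q\log U_j\;Z_{j0}\,dy=-\frac\nu{q+1}\int U^{q+1}dy.$$
So by \eqref{par} that term equals $-\nu c_1\ell^{-m}(1+o(1))$. Finally we expand $W_j$ at $x_j$ and use $Y_{j0}=\lambda_j\partial_{\lambda_j}U_j^q$ and $Y_{ji}=\partial_iU_j^q$. Up to negligible terms,
$$\int_{B_j}Y_{j0}W_j\,dy=\nu c_1\ell^{-m}\sum_{k\ne j}P_{jk},\qquad\int_{B_j}Y_{ji}W_j\,dy=mc_1\ell^{-m-1}\sum_{k\ne j}P_{jk}\frac{(\xi_j-\xi_k)_i}{|\xi_j-\xi_k|^2}.$$
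Adding these expressions proves \eqref{red}.

\underline{Step 4.} Since $w$ is $\Gamma$-invariant, the quantities ${\mathcal E}_{ji}$ are determined by six numbers, as in \eqref{six}. By \eqref{red} and Proposition~\ref{P3}\,(i), they all vanish at some point of ${\mathcal P}$. At this point $E=o(1)$ and $w=\G[w_+^p]$. Since $w_+\not\equiv0$, we conclude that $w>0$. $\Box$

\section{Proof of Theorem~\ref{T1}: the profile rotates}

\begin{proposition}\label{P5}
The configuration in Proposition~{\rm\ref{P4}} has $\omega\ne0$ for all large $\ell$.
\end{proposition}

Suppose, on the contrary, that $\omega=0$ along a sequence $\ell\to\infty$. We may assume that the configurations converge. The limit is a zero of $E$, so ${\mathcal T}\ne0$ there by Proposition~\ref{P3}\,(ii). We shall show that ${\mathcal T}=0$.

Put $f:=w^p$. By Lemma~\ref{L2}, $w(x_j+\cdot)$ converges to a bubble in $C^2_{loc}$. So $w$ has a critical point $\bar x_j=x_j+o(1)$. Let $\eta_j$ be a cut-off function, radial about $\bar x_j$, equal to $1$ in $B(\bar x_j,\kappa\ell)$ and supported in $B(\bar x_j,2\kappa\ell)$, with $|\nabla^k\eta_j|\le C\ell^{-k}$.

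Choose an orthogonal involution $\sigma_j$ with
$$\sigma_j\bar x_j=\bar x_j,\qquad\sigma_jJ=-J\sigma_j.$$
Complex conjugation in a suitable unitary basis of ${\bf C}^2$ will do. Since $\omega=0$, the operator $\G$ commutes with $\sigma_j$. The next lemma will show that a bubble exerts almost no torque on itself.

\begin{lemma}\label{L5}
We have $|f-f\circ\sigma_j|\le C\ell^{-m-2}d_j^{2-2\theta}$ in $B(\bar x_j,2\kappa\ell)$.
\end{lemma}
{\bf Proof.}
Let $h:=w-w\circ\sigma_j$ and $g:=f-f\circ\sigma_j$. Then $h=\G[g]$, $h(\bar x_j)=0$ and $\nabla h(\bar x_j)=0$. We write $g=Vh$, where
$$V:=p\int_0^1\big(tw+(1-t)\,w\circ\sigma_j\big)^{p-1}dt.$$
By Lemma~\ref{L2}, $|\nabla^kV|\le Cd_j^{-2\theta-k}$ in $B(\bar x_j,2\kappa\ell)$. Let $\Theta$ be the supremum of $|\nabla^2h|$ over this ball. Since $|h|\le C\Theta d_j^2$, it suffices to prove $\Theta\le C\ell^{-m-2}$.

\underline{Step 1.} We have
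\begin{equation}\label{h2}
\nabla^2h=\G_{\alpha+2}[\nabla^2(\eta_jVh)]+\nabla^2\G[(1-\eta_j)g],\qquad|\nabla^2(\eta_jVh)|\le C\Theta d^{-2\theta}.
\end{equation}
The function $(1-\eta_j)g$ vanishes in $B(\bar x_j,\kappa\ell)$. It has bounded $L^1$ norm in $B(0,R)$ and is $O(R^{-N-\theta})$ outside. By \eqref{G} and \eqref{drift}, for $y\in B(\bar x_j,\kappa\ell/2)$,
$$\big|\nabla^2S(t_s)[(1-\eta_j)g]\big|(y^s)\le C\min\{\ell+s^{\frac1\theta},R\}^{-N-2}.$$
So the last term of the identity in \eqref{h2} is $O(\ell^{-m-2})$ in that ball. In the rest of $B(\bar x_j,2\kappa\ell)$, Lemma~\ref{L2} gives $|\nabla^2h|\le C\ell^{-m-2}$. With Lemma~\ref{L1}\,(i) we obtain
$$|\nabla^2h|\le C\Theta d_j^{-\theta}+C\ell^{-m-2}\quad\mbox{in }B(\bar x_j,2\kappa\ell).$$

Suppose that $\Theta\ell^{m+2}\to\infty$ along a subsequence. Then the supremum $\Theta$ is attained at a bounded distance from $\bar x_j$. By \eqref{h2} and Lemma~\ref{L1}\,(iv), a subsequence of $h(\bar x_j+\cdot)/\Theta$ converges in $C^2_{loc}$ to some $H$. After a dilation which makes the limiting bubble equal to $U$, we have
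\begin{equation}\label{H}
\nabla^2H=I[\nabla^2(V_0H)],\qquad V_0:=qU^{q-1},\qquad H(0)=0,\qquad\nabla H(0)=0.
\end{equation}
Moreover, $\nabla^2H$ is bounded and is not identically zero.

\underline{Step 2.} We show that \eqref{H} forces $H=0$. Suppose $\nabla^2H=O(\langle y\rangle^{-b})$ with $0\le b<1$. Then $\nabla^2(V_0H)=O(\langle y\rangle^{-b-2\theta})$. So \eqref{H} improves $b$ to any exponent below $\min\{b+\theta,m\}$. After finitely many steps we reach $b>1$, and hence $\nabla H$ is bounded.

It follows that $\nabla H=I[\nabla(V_0H)]+e$ with a constant vector $e$. Multiply by $U^q$ and integrate. Since
$$\int U^qI[\nabla(V_0H)]\,dy=\int U\nabla(V_0H)\,dy=-\int H\nabla U^q\,dy=\int U^q\nabla H\,dy,$$
we get $e=0$. The same iteration, applied now to $\nabla H$, gives $\nabla H=O(\langle y\rangle^{-b})$ with $b>1$. Thus $H$ is bounded and $H-I[V_0H]$ is constant. By (N), $H$ is a combination of $\frac m2U+y\cdot\nabla U$ and the $\partial_iU$. The conditions at the origin give $H=0$, a contradiction. $\Box$

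\medskip\noindent
{\bf Proof of Proposition~\ref{P5}.}

\underline{Step 1.} Set $f_0:=\chi f$ and
$$\Xi:=\int f_0\,Jy\cdot\nabla\G[f_0]\,dy.$$
Since $\chi$ is radial, $\int f_0\,Jy\cdot\nabla w\,dy=0$. We also have $|\G[f-f_0]|\le C\delta^{-1}R^{-N-\theta}=CR^{-N}$, and $\int|Jy\cdot\nabla f_0|\,dy\le C\ell$ by Lemma~\ref{L2}. As $w=\G[f_0]+\G[f-f_0]$ and $R\ge\ell^2$, integration by parts gives
\begin{equation}\label{zero}
\Xi=O(\ell R^{-N})=o(\delta\ell^{2\theta-N}).
\end{equation}

\underline{Step 2.} We compute $\Xi$ in a second way. Because $G$ is radial,
$$aJy\cdot\nabla G(ay-y',t)=Jy'\cdot\nabla G(ay-y',t).$$
The integral of this kernel against $f_0(y)f_0(y')$ vanishes at $a=1$, as one sees by exchanging $y$ and $y'$. Its derivative in $a$ is $B_{a,t}(f_0,f_0)$, where
$$B_{a,t}(g_1,g_2):=\iint g_1(y)g_2(y')\;Jy'\cdot\nabla^2G(ay-y',t)\,y\;dy\,dy'.$$
By the definition of $\G$, we therefore have
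\begin{equation}\label{Xi}
\Xi=-\int_0^\infty e^{-\alpha\delta s}\int_{e^{-\delta s}}^1B_{a,t_s}(f_0,f_0)\,da\,ds.
\end{equation}
If $\delta s\ge1$, then $|B_{a,t_s}(f_0,f_0)|\le CR^{-N}$. This range contributes $O(\delta R^{2\theta-N})=o(\delta\ell^{2\theta-N})$.

From now on $\delta s\le1$ and $e^{-\delta s}\le a\le1$, and we write $B=B_{a,t_s}$. The interval of $a$ has length at most $\delta s$. Decompose
$$f_0=\sum_jf_j+f_*,\qquad f_j:=\eta_jf.$$
In the estimates below we may integrate first in either variable, since
$$\nabla^2G(ay-y',t)=a^{-N-2}\nabla^2G(y-y'/a,a^{-\theta}t).$$

{\it Terms containing $f_*$.} By Lemma~\ref{L2},
$$|\nabla^i(yf_*)|\le C\ell^{-\frac\theta2}(\ell+|y|)^{-b-i},\qquad b:=N-1+\frac\theta2<N.$$
Lemma~\ref{L3} then gives
$$|B(g,f_*)|+|B(f_*,g)|\le C\ell^{-\theta}(\ell+s^{\frac1\theta})^{-N}\|g\|_{L^1}.$$
These terms contribute $O(\delta\ell^{\theta-N})$ to \eqref{Xi}.

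{\it The terms $B(f_j,f_j)$.} Put $\tilde f_j:=f_j\circ\sigma_j$ and $g_j:=f_j-\tilde f_j$. Since $\sigma_j$ anticommutes with $J$, we have $B(\tilde f_j,\tilde f_j)=-B(f_j,f_j)$. Hence
$$2B(f_j,f_j)=B(g_j,f_j)+B(\tilde f_j,g_j).$$
Apply Lemma~\ref{L3}, with $b=N+\theta$ and $r=1$, to $yf_j/\ell$ and $y\tilde f_j/\ell$. Together with \eqref{drift} and Lemma~\ref{L5}, this yields
$$|B(f_j,f_j)|\le C\ell^{-m}\int_{B(\bar x_j,2\kappa\ell)}d_j^{2-2\theta}\,(d_j+s^{\frac1\theta})^{-N-2}\,dy.$$
Now $\int_0^\infty s(d_j+s^{1/\theta})^{-N-2}ds=Cd_j^{2\theta-N-2}$. So these terms contribute $O(\delta\ell^{-m}\log\ell)$, which is $o(\delta\ell^{2\theta-N})$.

{\it The terms $B(f_j,f_k)$ with $j\ne k$.} By \eqref{G} and \eqref{drift}, $|B(f_j,f_k)|\le C(\ell+s^{1/\theta})^{-N}$. The measures $\ell^Nf_j(\ell x)\,dx$ converge to the point mass of size $M_j:=\lambda_j^\nu\int U^qdy$ at $\xi_j$. Thus, for $s=\ell^\theta t$ with $t>0$ fixed,
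$$\ell^NB(f_j,f_k)\to M_jM_k\;J\xi_k\cdot\nabla^2G(\xi_j-\xi_k,t)\,\xi_j,$$
uniformly in $a$.

\underline{Step 3.} Since $N>2\theta$, the function $t(1+t^{1/\theta})^{-N}$ is integrable on $(0,\infty)$. Also $\int_0^\infty tG(x,t)\,dt=c|x|^{2\theta-N}$ with $c>0$. By \eqref{zero}, \eqref{Xi} and dominated convergence,
\begin{equation}\label{fin}
\sum_{j\ne k}M_jM_k\;J\xi_k\cdot\big(\nabla^2|x|^{2\theta-N}\big)\big|_{x=\xi_j-\xi_k}\,\xi_j=0.
\end{equation}
The Hessian has the form
$$\nabla^2|x|^{2\theta-N}=c'|x|^{-2\nu'}{\rm Id}+c''|x|^{-2\nu'-2}\,x\otimes x,\qquad c''>0.$$
For $x=\xi_j-\xi_k$ we have $J\xi_k\cdot x=J\xi_k\cdot\xi_j$ and $2x\cdot\xi_j=|x|^2+|\xi_j|^2-|\xi_k|^2$. Since $J\xi_k\cdot\xi_j$ is antisymmetric in $(j,k)$, only the term with $|\xi_j|^2-|\xi_k|^2$ survives the summation. So the left side of \eqref{fin} is a positive multiple of ${\mathcal T}$. Hence ${\mathcal T}=0$, which is the desired contradiction. $\Box$

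\medskip\noindent
{\bf Proof of Theorem~\ref{T1}.}
Let $p>p_S$ be so close to $p_S$ that Propositions~\ref{P4} and \ref{P5} apply to the $\ell$ given by \eqref{par}. Set
$$\Phi(y):=(\theta\delta)^{-\beta}\,w\big((\theta\delta)^{-\frac1\theta}y\big),\qquad\Omega:=\frac\omega\theta\ne0.$$
By \eqref{W},
\begin{equation}\label{Phi}
L\Phi+\beta\Phi+\Big(\frac y\theta+\Omega Jy\Big)\cdot\nabla\Phi=\Phi^p.
\end{equation}
Hence \eqref{rot} is a solution. The function $w(x_1+\cdot)$ is locally close to a bubble, and $|Jx_1|\asymp\ell$. So $w$ is not constant on the circle $\{e^{sJ}x_1\}$, and $Jy\cdot\nabla\Phi\not\equiv0$.

It remains to prove the decay. Here constants may depend on $\ell$. For $0<b<N$ we have $S(t_s)\langle\cdot\rangle^{-b}\le C\langle\cdot\rangle^{-b}$. Hence, if $b\ne\alpha$,
$$\G[\langle\cdot\rangle^{-b}](y)\le C\int_0^\infty e^{-\alpha\delta s}\langle e^{-\delta s}y\rangle^{-b}ds\le C\langle y\rangle^{-\min\{b,\alpha\}}.$$
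Fix $b\in(\alpha/p,\alpha)$ with $bp<N$. Since $w\in C_\infty$, for any $\eta>0$ we have $w^p\le\eta w+C_\eta\langle y\rangle^{-b}$. For small $\eta$, iteration of $w=\G[w^p]$ gives $w\le C\langle y\rangle^{-b}$. One more application of $\G$ gives $w\le C\langle y\rangle^{-\alpha}$. $\Box$

\section{Proof of Theorem~\ref{T2}}

For a solution $u$, put $\hat v(y,\tau):=v(e^{-\Omega\tau J}y,\tau)$. Then problem \eqref{P} becomes
\begin{equation}\label{hat}
\partial_\tau\hat v+L\hat v+\beta\hat v+\Big(\frac y\theta+\Omega Jy\Big)\cdot\nabla\hat v=\hat v_+^p+g,\qquad\|g(\tau)\|_\infty\le e^{-p\beta\tau}\|\mu\|_\infty,
\end{equation}
for $\tau\ge\tau_0:=-\log T$. We regard \eqref{hat} as an integral equation in the space $C_b$ of bounded continuous functions. Its linear semigroup is
$$P(s)h(y):=e^{-\beta s}\,[S(1-e^{-s})h]\big(e^{-s/\theta}e^{-\Omega sJ}y\big),\qquad\|P(s)\|=e^{-\beta s}.$$

By \eqref{Phi} and Gronwall's inequality, the map from time $\tau_0+k$ to time $\tau_0+k+1$ is defined near $\Phi$ for small $T$. It has the form
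$$\Phi+h\mapsto\Phi+{\mathcal M}h+{\mathcal N}_k(h),\qquad\|{\mathcal N}_k(0)\|_\infty\le CT^{p\beta}e^{-p\beta k}.$$
Here ${\mathcal M}$ is the time-one map of the equation linearized at $\Phi$. The Lipschitz constant of ${\mathcal N}_k$ on a ball about zero is as small as we wish, uniformly in $k$, if the ball and $T$ are small.

Since $p\Phi^{p-1}\in C_\infty$, the operator ${\mathcal M}-P(1)$ is compact and takes values in $C_\infty$. So the spectrum of ${\mathcal M}$ in $\{|z|>e^{-\beta}\}$ consists of isolated eigenvalues of finite multiplicity. The generalized eigenfunctions lie in $C_\infty$, because $(z-P(1))^{-1}$ preserves $C_\infty$.

Increasing $\gamma$ slightly if necessary, we may assume that the circle $|z|=e^{-\gamma}$ misses the spectrum. Let $\pi_s$ and $\pi_u$ be the spectral projections for its interior and exterior. Then $X_u:=\pi_uC_b$ is a finite-dimensional subspace of $C_\infty$. For small $\zeta\in\pi_sC_b$, consider
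$$h_k={\mathcal M}^k\zeta+\sum_{i<k}{\mathcal M}^{k-1-i}\pi_s{\mathcal N}_i(h_i)-\sum_{i\ge k}{\mathcal M}^{k-1-i}\pi_u{\mathcal N}_i(h_i),\qquad k\ge0,$$
where negative powers of ${\mathcal M}$ are taken in $X_u$. The right side is a contraction on a small ball for the norm $\sup_ke^{\gamma k}\|h_k\|_\infty$. Its fixed point satisfies $h_{k+1}={\mathcal M}h_k+{\mathcal N}_k(h_k)$ and
$$h_0=\zeta+{\mathcal H}(\zeta),\qquad{\mathcal H}(\zeta)\in X_u,\qquad\|{\mathcal H}(0)\|_\infty\le CT^{p\beta}.$$
The Lipschitz constant of ${\mathcal H}$ is as small as we wish. By Gronwall's inequality on each unit interval, the solution of \eqref{hat} with initial value $\Phi+h_0$ satisfies $\|\hat v(\tau)-\Phi\|_\infty\le Ce^{-\gamma\tau}$.

We finally choose $\zeta$ so that $\Phi+h_0$ is smooth, nonnegative and compactly supported. Since $C_0^\infty(\R^N)$ is dense in $C_\infty$, there is a linear map ${\mathcal L}:X_u\to C_0^\infty(\R^N)$ with $\pi_u{\mathcal L}={\rm id}$. Let $\chi_n$ be a smooth cut-off function with $0\le\chi_n\le1$ and $\chi_n=1$ in $B(0,n)$. Then $e_n:=(\chi_n-1)\Phi$ tends to zero uniformly.

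The function $h_0:=e_n+{\mathcal L}a$, with $a\in X_u$, has the required form $\zeta+{\mathcal H}(\zeta)$ precisely when
$$a={\mathcal H}\big(\pi_s(e_n+{\mathcal L}a)\big)-\pi_ue_n.$$
For large $n$ and small $T$, the contraction mapping theorem gives a solution $a$, and $a\to0$ as $n\to\infty$ and $T\to0$. All the functions ${\mathcal L}a$ are supported in one compact set, on which $\Phi$ has a positive lower bound. Thus $\Phi+h_0=\chi_n\Phi+{\mathcal L}a$ is nonnegative and belongs to $C_0^\infty(\R^N)$. Since $g\ge0$, the solution $\hat v$ is nonnegative. Returning to the variables $(x,t)$, we obtain Theorem~\ref{T2}. $\Box$

\end{document}
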